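\documentclass[reqno,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{conj}[theo]{Conjecture}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\HH}{\mathbb H}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\EE}{{\bf E}}
\newcommand{\FF}{{\bf F}}
\newcommand{\GG}{{\bf G}}
\newcommand{\ee}{{\bf e}}
\newcommand{\M}{\mathcal M}
\newcommand{\calL}{\mathcal L}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\trdeg}{\operatorname{trdeg}}

\begin{document}

\title{Theta constants, $2^i$ and other classical numbers\\ outside the ring of values of $E$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
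We exhibit classical constants that lie outside the ring $\EE$ of values of $E$-functions at algebraic points, or even outside its field of fractions $\FF$. For every algebraic $q$ with $0<|q|<1$, at most five of the theta constants $\sum_{k\in\Z}q^{nk^2}$, $n\geq1$, belong to $\FF$, and those for which $n$ is a large prime are linearly independent over $\FF$. Similar results hold for all modular forms. We also prove that $2^i$, the value of the modular invariant at $q=i/2$ and the lemniscatic value $\wp(2+i)$ are not in $\EE$.
\end{abstract}

\section{Introduction}

The $E$-functions of Siegel \cite{siegel} are the power series $\sum_{n\geq0}a_nz^n/n!$ with algebraic coefficients that satisfy a non-zero linear differential equation over $\Qbar(z)$ and the following growth condition. For some $C>0$ and all $n$, the Galois conjugates of $a_n$ and the least common denominator of $a_0,\ldots,a_n$ are at most $C^{n+1}$ in modulus. The basic examples are $e^z$ and the Bessel function $J_0$. We fix an embedding $\Qbar\subset\C$. The values of $E$-functions at algebraic points form a ring $\EE$, and each of them can be written as the value of an $E$-function at $1$. We denote by $\FF$ the field of fractions of $\EE$.

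\bigskip

Algebraic relations inside $\EE$ are well understood, thanks to Siegel, Shidlovskii, Andr\'e and Beukers. Much less is known about which numbers belong to $\EE$. Fischler and Rivoal proved that Liouville numbers do not \cite{liouville}. In \cite{field} they point out that rational approximation is not expected to exclude the natural constants of analysis, and they show by another method that $1/(e+1)$, $1/J_0(1)$ and the inverses of certain values of Kummer's function are not in $\EE$. These examples are built from elements of $\EE$, and they lie in $\FF$.

In this paper we reach constants whose definitions do not involve values of $E$-functions. They come from three classical families of transcendental numbers: values of modular forms, values of elliptic functions, and Gelfond--Schneider numbers. As far as we know, no number of these kinds had been shown to lie outside $\EE$. We write $q=e^{2i\pi\tau}$ for $\tau$ in the upper half-plane $\HH$, and $J(q)=j(\tau)=q^{-1}+744+\cdots$ for the modular invariant.

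\begin{theo}\label{th1}
Let $q$ be an algebraic number with $0<|q|<1$.
\begin{itemize}
\item[$(i)$] At most five of the numbers $\sum_{k\in\Z}q^{nk^2}$, $n\geq 1$, belong to $\FF$. The same holds for the numbers $\prod_{k\geq1}(1-q^{nk})$, $n\geq1$.
\item[$(ii)$] If $q$ is not real but has a real power, then $J(q)\notin\EE$. For instance, $J(i/2)\notin\EE$.
\item[$(iii)$] Let $\wp$ be a Weierstrass function with algebraic invariants, and $u\in\Qbar^\times$. At most one of the numbers $\wp(ru)$, $r\in\Q_{>0}$, belongs to $\EE$. If $g_2=4$ and $g_3=0$, then $\wp(2+i)\notin\EE$.
\item[$(iv)$] Let $\lambda\neq0$ be a logarithm of an algebraic number, and $b\in\Qbar\setminus\Q$. Then $e^{b\lambda/n}\in\FF$ for only finitely many integers $n\geq1$. If $|e^{b\lambda}|$ is algebraic, then $e^{b\lambda}\notin\EE$.
\end{itemize}
\end{theo}

Thus $2^i$ and $(-1)^{\sqrt2}$ are not values of $E$-functions. For large $n$, the numbers $e^{\pi/n}$ and $2^{\sqrt2/n}$ are not even quotients of such values.

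\bigskip

Assertion $(i)$ is a special case of a statement on all modular forms. Our forms have algebraic Fourier coefficients, integral or half-integral weight, and arbitrary level. They may have poles unless they are said to be holomorphic (see \S\ref{subsec41}).

\begin{theo}\label{th2}
Let $\tau_0\in\HH$ be such that $j(\tau_0)$ is transcendental.
\begin{itemize}
\item[$(i)$] Let $k>0$. The holomorphic modular forms $f$ of weight $k$, of all levels together, such that $f(\tau_0)\in\FF$ make up a $\Qbar$-vector space of dimension at most $1+200k/21$.
\item[$(ii)$] Let $f$ be a non-constant modular form, and $L\subset\C$ a finitely generated extension of $\FF$. There exists $p_0$ such that $1$ and the numbers $f(p\tau_0)$, for all primes $p\geq p_0$, are linearly independent over $L$. There also exists $c>0$ such that $[L(f(n\tau_0)):L]\geq cn$ for all $n\geq1$, this degree being possibly infinite.
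\end{itemize}
\end{theo}

The assumption on $\tau_0$ holds when $e^{2i\pi\tau_0}$ is algebraic, by the theorem of Barr\'e-Sirieix, Diaz, Gramain and Philibert \cite{BDGP}. It also holds when $\tau_0$ is algebraic of degree at least $3$, by a theorem of Schneider \cite{schneider}. For example, the numbers $\sum_{k\geq1}2^{-pk^2}$, with $p$ running through the large primes, are linearly independent over the field generated by all values of all $E$-functions.

\bigskip

These results fall short of the central conjecture of the subject, which predicts that no transcendental value of a $G$-function belongs to $\EE$. In particular, we do not prove that $\pi\notin\EE$. Nor can we locate the possible exceptions in Theorem~\ref{th1}, and the constants $p_0$ and $c$ are ineffective. We return to these limitations in \S\ref{secopen}.

\bigskip

The proofs rest on a geometric property of $\EE$: each of its finitely generated subalgebras embeds in the coordinate ring of a connected linear algebraic group (Proposition~\ref{propfonda}). This follows from Beukers' lifting theorem \cite{beukers}, and it is essentially contained in Andr\'e's theory of solution algebras \cite{andre}; see also \cite{AF}, and \cite{FJ} for the Galois theory of $E$-operators. The embedding is a variant of the morphism $\Phi_\theta$ of \cite{field}, in which a differential Galois group takes the place of asymptotic expansions.

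The consequence is that a curve with a transcendental point over $\FF$ has genus $0$, and that over a finitely generated extension of $\FF$ it has bounded gonality. A single transcendental number is not constrained by this, so we attach to each of our constants a whole curve, in one of two ways.
\begin{itemize}
\item The numbers $f(n\tau_0)$ give a point on a tower of modular curves, and Abramovich \cite{abramovich} proved that the gonality grows linearly along such a tower. The use of gonality to obtain open image theorems is borrowed from the theory of elliptic curves over function fields \cite{abramovich,poonen}.
\item The ring $\EE$ is stable under complex conjugation. For the individual constants of Theorem~\ref{th1}, the pair $(\xi,\overline\xi)$ lies on an algebraic curve.
\end{itemize}
For Theorem~\ref{th1}$(iv)$ we also need to know the units of $\EE$. They were conjectured to be the numbers $\beta e^\alpha$ with $\alpha\in\Qbar$ and $\beta\in\Qbar^\times$ (see \cite[Conjecture~1.2]{field} and \cite{RR}). This is obtained along the way, in Proposition~\ref{propexp}.

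\bigskip

The results we need on $E$-functions are collected in \S\ref{secrel}. In \S\ref{secmorph} we construct the embedding and derive its consequences for curves. Theorem~\ref{th2} is proved in \S\ref{secmod} and Theorem~\ref{th1} in \S\ref{secproof}. We end with open questions in \S\ref{secopen}.

\section{Algebraic relations between values of $E$-functions}\label{secrel}

We call {\em system} a column vector $\ee={}^t(e_1,\ldots,e_n)$ of $E$-functions such that $\ee'=A\ee$ for some $A\in M_n(\Qbar[z,1/z])$. Two systems can be concatenated into a third one. To a system we attach the ring
$$R_\ee=\Qbar[e_1(1),\ldots,e_n(1)]\subset\EE,$$
its field of fractions $F_\ee$, and the affine variety $X_\ee=\operatorname{Spec}R_\ee\subset\A^n$. Since $\Qbar$ is algebraically closed, $X_\ee$ remains reduced and irreducible over $\C$.

\begin{theo}[Siegel, Shidlovskii, Beukers]\label{thSSB}
\
\begin{itemize}
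\item[$(i)$] Every finite subset of $\EE$ is contained in $R_\ee$ for some system $\ee$.
\item[$(ii)$] For every system $\ee$ we have $\dim X_\ee=\trdeg_{\C(z)}\C(z)(\ee)$.
\item[$(iii)$] If $P\in\Qbar[Y_1,\ldots,Y_n]$ vanishes at $\ee(1)$, there exists $\widetilde P\in\Qbar[z,Y_1,\ldots,Y_n]$ such that $\widetilde P(z,\ee(z))=0$ and $\widetilde P(1,Y)=P(Y)$.
\end{itemize}
\end{theo}

Assertion $(ii)$ is the Siegel--Shidlovskii theorem \cite{shid}. The transcendence degrees over $\Qbar(z)$ and over $\C(z)$ agree because the Taylor coefficients are algebraic. Assertion $(iii)$ is \cite[Theorem~1.3]{beukers}, applied after adjoining the function $1$.

For $(i)$, let $f_1,\ldots,f_m$ be $E$-functions. By \cite[Theorem~1.5]{beukers}, the $\Qbar(z)$-vector space spanned by them and their derivatives has a basis $\ee$ which is a system. By \cite[Corollary~1.4]{beukers}, the numbers $e_j(1)$ are linearly independent over $\Qbar$. Hence the coordinates of $f_i$ in this basis have no pole at $1$, and $f_i(1)\in R_\ee$.

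\bigskip

We now recall some differential Galois theory \cite[Chapters~1 and~2]{vdPS}. All solutions of $Y'=AY$ are holomorphic at $1$. Their components generate a Picard--Vessiot extension $\calL$ of $\C(z)$, inside the field of germs of meromorphic functions at $1$. We denote by $G=G_\ee$ the {\em identity component} of its Galois group. It acts linearly on the space of solutions, which is identified with $\C^n$ by evaluation at $1$.

The fixed field of $G$ is a finite extension of $\C(z)$, unramified outside $0$ and $\infty$. It is therefore $\C(w)$ with $w^N=z$ for some $N\geq1$, and we choose the branch such that $w(1)=1$. If $H\subset G$ is the stabilizer of $\ee$, the Galois correspondence gives
\begin{equation}\label{eqgalois}
\calL^H=\C(w)(\ee)\qquad\mbox{and}\qquad \dim G-\dim H=\trdeg_{\C(z)}\C(z)(\ee).
\end{equation}

Finally, we use two properties of a connected complex linear algebraic group $G$. It is a smooth rational variety \cite[\S14.14]{borel}. Moreover, by Rosenlicht's theorem \cite{rosenlicht}, the units of $\C[G]$ are the functions $c\chi$, where $c\in\C^\times$ and $\chi$ is a character of $G$.

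\section{A morphism to the coordinate ring of a group}\label{secmorph}

\begin{prop}\label{propfonda}
Let $\ee$ be a system. There is a morphism of $\Qbar$-algebras $\Psi_\ee:R_\ee\to\C[G_\ee]$ such that
$$\Psi_\ee(e_i(1))(\sigma)=(\sigma e_i)(1)\qquad(1\leq i\leq n,\ \sigma\in G_\ee).$$
It has the following properties.
\begin{itemize}
\item[$(i)$] The induced map $R_\ee\otimes_{\Qbar}\C\to\C[G_\ee]$ is injective. In particular, $\Psi_\ee$ extends to an embedding $F_\ee\to\C(G_\ee)$, and $\Psi_\ee(\xi)$ is constant only if $\xi\in\Qbar$.
\item[$(ii)$] If $\tilde\ee$ is the concatenation of $\ee$ with another system, then the restriction map $\rho:G_{\tilde\ee}\to G_\ee$ is surjective, and $\Psi_{\tilde\ee}(\xi)=\Psi_\ee(\xi)\circ\rho$ for all $\xi\in F_\ee$.
\end{itemize}
\end{prop}

\begin{proof}
Consider the morphism $\phi:G_\ee\to\C^n$ given by $\phi(\sigma)=(\sigma\ee)(1)$. Let $P$ be a polynomial with algebraic coefficients that vanishes at $\ee(1)$, and lift it to $\widetilde P$ by Theorem~\ref{thSSB}$(iii)$. Applying $\sigma$ gives $\widetilde P(z,\sigma\ee)=0$, and evaluating at $1$ gives $P(\phi(\sigma))=0$. Thus $\phi$ takes its values in $X_\ee(\C)$, and we let $\Psi_\ee$ be the pull-back by $\phi$.

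The image of $\phi$ has dimension $\dim G_\ee-\dim H$. This equals $\dim X_\ee$, by \eqref{eqgalois} and Theorem~\ref{thSSB}$(ii)$. Since $X_\ee$ is reduced and irreducible over $\C$, the map $\phi$ is dominant and $R_\ee\otimes\C\to\C[G_\ee]$ is injective. Assume now that $\Psi_\ee(a/b)$ is a constant $c$, with $a,b\in R_\ee$ and $b\neq0$. Then $a\otimes1=b\otimes c$, so that $c\in\Qbar$ and $a=cb$. This proves $(i)$.

Restriction to a Picard--Vessiot subextension is surjective on Galois groups, hence on their identity components. The formula in $(ii)$ follows from the definition of $\Psi$.
\end{proof}

By a {\em function field} we mean a finitely generated extension of $\Qbar$ of transcendence degree $1$. Its {\em gonality} is the least degree of a non-constant rational function on the corresponding complex curve.

\begin{coro}\label{corgon}
Let $L$ be a finitely generated extension of $\FF$. The function fields contained in $L$ have bounded gonality. Those contained in $\FF$ are of the form $\Qbar(t)$.
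\end{coro}

\begin{proof}
Write $L$ as an extension of finite degree $d$ of a purely transcendental extension $\FF(t_1,\ldots,t_s)$, taking $s=0$ and $d=1$ if $L=\FF$. We prove that every function field $K=\Qbar(C)\subset L$ has gonality at most $d$. This gives both assertions.

Choose a primitive element of $L$ over $\FF(t_1,\ldots,t_s)$. Only finitely many elements of $\FF$ occur in its minimal polynomial and in the expressions of a set of generators of $K$. Hence there is a system $\ee$ such that $k_0=F_\ee(t_1,\ldots,t_s)$ satisfies $[k_0K:k_0]\leq d$. A model of $k_0K$ is then an irreducible variety $Y$ with two dominant rational maps: one to $C$, and one of degree at most $d$ to $X_\ee\times\A^s$.

Extend scalars to $\C$. By Proposition~\ref{propfonda}, $X_\ee\times\A^s$ is dominated by the rational variety $G_\ee\times\A^s$. After pulling back $Y$, we obtain an irreducible variety $Y_1$ with a dominant rational map to $C$ and a dominant rational map of degree at most $d$ to an affine space $\A^r$.

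Let $u$ be a non-constant function on $C$, seen as a function on $Y_1$. Its characteristic polynomial over $\C(\A^r)$ has a non-constant coefficient, and this coefficient stays non-constant on a general line. Some component of the inverse image of this line is therefore a curve $Y_2$ that dominates $C$ and carries a non-constant function $x$ of degree at most $d$.

The norms of $x-c$ from $\C(Y_2)$ to $\C(C)$, for $c\in\C$, have degree at most $d$. They are not all constant, since otherwise $x$ would be algebraic over $\C$. So $C$ has gonality at most $d$.
\end{proof}

\begin{coro}\label{corpoles}
Assume that $\xi_1,\ldots,\xi_m\in\EE$ generate a function field $K$. Then at most two places of $K$ are poles of some $\xi_i$.
\end{coro}

\begin{proof}
Suppose that there are three such places. By Corollary~\ref{corgon} we may write $K=\Qbar(t)$ in such a way that they are $t=0,1,\infty$. The functions $t$, $1/t$ and $1/(1-t)$ are regular wherever all the $\xi_i$ are, so they are integral over $\Qbar[\xi_1,\ldots,\xi_m]$.

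Choose $\ee$ such that $R_\ee$ contains the $\xi_i$. Since $\C[G_\ee]$ is integrally closed, both $\Psi_\ee(t)$ and $1-\Psi_\ee(t)$ are units of this ring. Rosenlicht's theorem gives a relation $c\chi+c'\chi'=1$, where $\Psi_\ee(t)=c\chi$ and $cc'\neq0$. Distinct characters are linearly independent, so $\chi=\chi'=1$. Then $\Psi_\ee(t)$ is constant and $t\in\Qbar$, which is absurd.
\end{proof}

Two poles do occur, as the pair $(e,1/e)$ shows. The next result says that this is always caused by an exponential.

\begin{prop}\label{propexp}
Let $\xi\in\FF^\times$. Assume that $\xi$ is a unit of $\EE$, or that it has an $n$-th root in $\FF$ for infinitely many $n$. Then $\xi=\beta e^\alpha$ with $\alpha,\beta\in\Qbar$.
\end{prop}

\begin{proof}
Choose a system $\ee$ such that $\xi\in F_\ee$, and in the first case such that $\xi,1/\xi\in R_\ee$. Put $G=G_\ee$ and $\Psi=\Psi_\ee$.

\medskip

{\em Step 1: $\Psi(\xi)$ is a constant multiple of a character.} By Rosenlicht's theorem, it suffices to show that $\Psi(\xi)$ has neither zeros nor poles. This is clear in the first case.

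In the second case, let $\zeta\in\FF$ satisfy $\zeta^n=\xi$, and extend $\ee$ to a system $\tilde\ee$ with $\zeta\in F_{\tilde\ee}$. The map $\rho$ of Proposition~\ref{propfonda}$(ii)$ is a surjective morphism of algebraic groups in characteristic $0$, so it is smooth. If $Z$ is a prime divisor of $G$ and $\widetilde Z$ is a component of $\rho^{-1}(Z)$, we thus have
$$\ord_Z\Psi(\xi)=\ord_{\widetilde Z}\Psi_{\tilde\ee}(\xi)=n\,\ord_{\widetilde Z}\Psi_{\tilde\ee}(\zeta).$$
This holds for infinitely many $n$, so $\ord_Z\Psi(\xi)=0$.

In both cases $\Psi(\xi)=c\chi$ for a character $\chi$. The function $\Psi(\xi)$ is invariant under right translation by the stabilizer $H$ of $\ee$, so $\chi$ is trivial on $H$.

\medskip

{\em Step 2: $\chi$ is the character of an exponential.} Every representation of $G$ is the space of solutions in $\calL$ of a differential module over $\C(w)$ \cite[Theorem~2.33]{vdPS}. Hence there is $y\in\calL^\times$ such that $\sigma y=\chi(\sigma)y$ for all $\sigma\in G$. Its logarithmic derivative belongs to $\C(w)$, and $y\in\C(w)(\ee)$ by \eqref{eqgalois}. So $y$ is a meromorphic function of $w\in\C$ with a rational logarithmic derivative. After dividing it by a rational function, we may assume that $y=e^{Q(w)}$ with $Q\in\C[w]$ and $Q(0)=0$.

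We claim that $Q\in\Qbar[w]$. Embed $\C(w)(\ee)$ in $\C((w))$, and let an automorphism $\gamma$ of $\C$ over $\Qbar$ act on the coefficients. It fixes $w$ and $\ee$, so that $e^{Q^\gamma}\in\C(w)(\ee)$. If $Q$ had a transcendental coefficient, the polynomials $Q^\gamma$ would span a $\Q$-vector space of infinite dimension. Their exponentials would then generate a field of infinite transcendence degree over $\C(w)$, which is impossible. This proves the claim.

\medskip

{\em Step 3: evaluation at $1$.} Both $e^Q$ and $\ee$ have algebraic Taylor coefficients. Expanding a relation between them along a basis of $\C$ over $\Qbar$, we find $U,V\in\Qbar[w,Y_1,\ldots,Y_n]$ such that
\begin{equation}\label{eqUV}
e^{Q(w)}V(w,\ee)=U(w,\ee)\neq0.
\end{equation}
Choose such a pair for which $V(w,\ee)$ vanishes to the least possible order at $w=1$.

Suppose that this order is positive. Then $U(1,Y)$ and $V(1,Y)$ vanish at $\ee(1)$, and Theorem~\ref{thSSB}$(iii)$ lifts them to relations $\widetilde U$ and $\widetilde V$. The polynomials
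$$\frac{U(w,Y)-\widetilde U(w^N,Y)}{w-1}\qquad\mbox{and}\qquad\frac{V(w,Y)-\widetilde V(w^N,Y)}{w-1}$$
satisfy \eqref{eqUV} with a smaller order, a contradiction. Therefore $V(1,\ee(1))\neq0$.

Put $\alpha=Q(1)\in\Qbar$. By \eqref{eqUV} we have $e^\alpha=U(1,\ee(1))/V(1,\ee(1))\in F_\ee$. Applying $\sigma\in G$ to \eqref{eqUV} and then evaluating at $1$, we obtain $\Psi(e^\alpha)=e^\alpha\chi$. So $\Psi(\xi e^{-\alpha})$ is constant, and $\xi e^{-\alpha}\in\Qbar$ by Proposition~\ref{propfonda}$(i)$.
\end{proof}

\section{Values of modular forms}\label{secmod}

After fixing notation in \S\ref{subsec41}, we prove Theorem~\ref{th2}$(i)$ in \S\ref{subsec42}. In \S\ref{subsec43} we show that the values of modular functions are almost linearly disjoint from $\FF$. This is applied in \S\ref{subsec44} to prove Theorem~\ref{th2}$(ii)$.

\subsection{Modular functions and modular forms}\label{subsec41}

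Let $\M_N$ be the field of modular functions for $\Gamma(N)$ with algebraic Fourier coefficients, and let $\M=\bigcup_N\M_N$. We use the following standard facts \cite[Chapter~6]{shimura}.
\begin{itemize}
\item The field $\M_N$ is the function field of the curve $X(N)$ over $\Qbar$.
\item It is a Galois extension of $\Qbar(j)$, with group ${\rm SL}_2(\Z)/\pm\Gamma(N)$ acting by composition. We denote its degree by $D_N$.
\item The field $\M$ is stable under $\tau\mapsto n\tau$ for every $n\geq1$.
\end{itemize}
Moreover $\M$ contains the quotients $\eta(n\tau)/\eta(\tau)$, where $\eta(\tau)=q^{1/24}\prod_{m\geq1}(1-q^m)$.

An intermediate field of degree $D$ over $\Qbar(j)$ corresponds to a congruence subgroup of index $D$ in ${\rm PSL}_2(\Z)$. The main result of \cite{abramovich} can thus be stated as follows.

\begin{theo}[Abramovich]\label{thabr}
A field $K$ with $\Qbar(j)\subset K\subset\M_N$ has gonality at least $\frac7{800}[K:\Qbar(j)]$.
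\end{theo}

For $k\in\frac12\Z$, a {\em modular form of weight $k$} will be a function $f=h\eta^{2k}$ with $h\in\M$. We say that $f$ is {\em holomorphic} if $f^{24}$ is a holomorphic modular form of weight $24k$ in the usual sense. Equivalently, $h$ has no pole in $\HH$, and
\begin{equation}\label{eqcusp}
\ord_x h\geq\frac k{12}\,\ord_x j\qquad\mbox{at every cusp }x.
\end{equation}
This includes the usual forms of integral weight for congruence subgroups with algebraic coefficients. The functions $\eta(n\tau)$ and $\vartheta(n\tau)$ are holomorphic forms of weight $1/2$, where
$$\vartheta(\tau)=\sum_{m\in\Z}q^{m^2}=\frac{\eta(2\tau)^5}{\eta(\tau)^2\eta(4\tau)^2}.$$

From now on we assume that $j(\tau_0)$ is transcendental. Every non-zero element of $\M$ is algebraic over $\Qbar(j)$, so it has neither a zero nor a pole at $\tau_0$. Evaluation at $\tau_0$ is therefore an embedding of $\M$ in $\C$, and we denote by $\M(\tau_0)$ and $\M_N(\tau_0)$ the images of $\M$ and $\M_N$. A non-zero modular form has a finite non-zero value at $\tau_0$.

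\subsection{The dimension bound}\label{subsec42}

\begin{proof}[Proof of Theorem~\ref{th2}$(i)$]
Let $m\geq1$, and let $f_0,\ldots,f_m$ be linearly independent holomorphic forms of weight $k$ whose values at $\tau_0$ lie in $\FF$. Write $f_i=h_i\eta^{2k}$, with all the $h_i$ in the same field $\M_N$. The quotients $h_i/h_0$ generate a function field, which is embedded in $\FF$ by evaluation at $\tau_0$. By Corollary~\ref{corgon}, this field is $\Qbar(t)$ for some non-constant $t\in\M_N$.

The span of the $h_i/h_0$ has dimension $m+1$, so its non-zero elements have $m+1$ distinct orders at $t=0$. We can therefore find $h$ and $h'$ in the span of the $h_i$ such that $h/h'$, as a rational function of $t$, vanishes at $0$ to order at least $m$. Taking degrees on $X(N)$ and using Theorem~\ref{thabr}, we get
$$\deg(h/h')\geq m\deg t\geq\frac{7m}{800}\,D_N.$$

On the other hand, the polar divisor of $j$ on $X(N)$ has degree $D_N$. By \eqref{eqcusp}, there is a divisor $\mathfrak D$ of degree at most $kD_N/12$ such that $\operatorname{div}h+\mathfrak D$ and $\operatorname{div}h'+\mathfrak D$ are effective. Their difference is the divisor of $h/h'$, so $\deg(h/h')\leq kD_N/12$.

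The level cancels when we compare the two bounds, and we obtain $m\leq 200k/21$.
\end{proof}

\subsection{Linear disjointness}\label{subsec43}

The following statement is an open image theorem for elliptic curves with transcendental invariant over $L$. Note that $L$ is not finitely generated over $\Qbar$.

\begin{prop}\label{propopen}
Let $L\subset\C$ be a finitely generated extension of $\FF$ that contains $j(\tau_0)$, and let $K_0=L\cap\M(\tau_0)$. Then $K_0\subset\M_{N_0}(\tau_0)$ for some $N_0$, and the fields $L$ and $\M(\tau_0)$ are linearly disjoint over $K_0$.
\end{prop}

\begin{proof}
By Corollary~\ref{corgon}, the gonality of $L\cap\M_N(\tau_0)$ is bounded independently of $N$. By Theorem~\ref{thabr}, so is its degree over $\Qbar(j(\tau_0))$. These fields form a directed family with union $K_0$, so $K_0$ is one of them.

The extension $\M(\tau_0)/K_0$ is Galois, and it meets $L$ in $K_0$. It is therefore linearly disjoint from $L$ over $K_0$.
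\end{proof}

\subsection{Application: the values $f(n\tau_0)$}\label{subsec44}

\begin{proof}[Proof of Theorem~\ref{th2}$(ii)$]
Enlarging $L$ only makes the conclusions stronger, so we assume that $L$ contains $j(\tau_0)$ and $f(\tau_0)$. Let $K_0$ and $N_0$ be as in Proposition~\ref{propopen}. Write $f=h\eta^{2k}$, and set
$$h_n(\tau)=\frac{f(n\tau)}{f(\tau)}\in\M,\qquad g(\tau)=(\tau/i)^{-k}f(-1/\tau)=h(-1/\tau)\,\eta(\tau)^{2k}.$$
Then
\begin{equation}\label{eqS}
h_n(-1/\tau)=n^{-k}\,\frac{g(\tau/n)}{g(\tau)}.
\end{equation}

Let $M$ be a common multiple of $24$, $N_0$ and the level of $h$. For large $\operatorname{Im}\tau$ we have an expansion $g(\tau)=\sum_\nu b_\nu e^{2i\pi\nu\tau/M}$. The function $g$ is not constant. Indeed, otherwise the periodic function $f$ would be a multiple of $\tau^{-k}$, hence constant. So we can fix $\nu\neq0$ such that $b_\nu\neq0$.

For $b\in\Z$, the translation $\tau\mapsto\tau+Mb$ fixes $g$ and every element of $\M_{N_0}$. It multiplies the term of index $\nu$ in the expansion of $g(\tau/n)$ by $e^{2i\pi\nu b/n}$.

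\medskip

We begin with the degree. By what precedes and \eqref{eqS}, the function $h_n(-1/\tau)$ has at least $n/|\nu|$ conjugates over $\M_{N_0}$. The same is true of $h_n$, because $\M_{N_0}$ is stable under $\tau\mapsto-1/\tau$. Proposition~\ref{propopen} now gives
$$[L(f(n\tau_0)):L]=[L(h_n(\tau_0)):L]=[K_0(h_n(\tau_0)):K_0]\geq n/|\nu|.$$

\medskip

We turn to linear independence. Let $\mathcal P$ be a finite set of primes greater than $|\nu|$. Suppose that $1$ and the $f(p\tau_0)$, $p\in\mathcal P$, are linearly dependent over $L$. Since $f(\tau_0)\in L^\times$, the numbers $1$ and $h_p(\tau_0)$ are linearly dependent over $L$, hence over $K_0$ by Proposition~\ref{propopen}. This yields a non-trivial linear relation between the functions $1$ and $h_p$, with coefficients in $\M_{N_0}$.

Substituting $-1/\tau$ for $\tau$ and using \eqref{eqS}, we obtain
$$v_0(\tau)+\sum_{p\in\mathcal P}v_p(\tau)\,g(\tau/p)=0,$$
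where the meromorphic functions $v_0$ and $v_p$ have period $M$ and are not all zero.

Fix $p\in\mathcal P$, and let $b$ be the product of the other primes of $\mathcal P$. The translation $\tau\mapsto\tau+Mb$ fixes every term except possibly the one of index $p$. It does not fix $g(\tau/p)$, because $p$ does not divide $\nu b$. Hence $v_p=0$. This holds for all $p\in\mathcal P$, so $v_0=0$ as well, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{th1}}\label{secproof}

Conjugating the Taylor coefficients of an $E$-function gives an $E$-function. Hence $\EE$ is stable under complex conjugation, a fact used in the last three parts of the proof. We write $q=e^{2i\pi\tau_0}$. By \cite{BDGP}, $j(\tau_0)$ is transcendental.

\bigskip

$(i)$ The forms $\vartheta(n\tau)$, $n\geq1$, are linearly independent, since the first non-constant term of $\vartheta(n\tau)$ is $2e^{2i\pi n\tau}$. The forms $\eta(n\tau)$ are linearly independent too, since they vanish to distinct orders at infinity. For $k=1/2$, the bound in Theorem~\ref{th2}$(i)$ is $1+100/21<6$. It remains to note that $\eta(n\tau_0)$ is the product of $\prod_{k\geq1}(1-q^{nk})$ and a non-zero algebraic number.

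\bigskip

$(ii)$ The assumption means that $2\operatorname{Re}\tau_0=a/b$, with coprime integers $a$ and $b\geq2$. Thus
$$\overline{J(q)}=j(-\overline{\tau_0})=j(\tau_0-a/b).$$
The matrix $\left(\begin{smallmatrix}b&-a\\0&b\end{smallmatrix}\right)$ is primitive of determinant $b^2$. It can therefore be written as $\gamma_1\left(\begin{smallmatrix}b^2&0\\0&1\end{smallmatrix}\right)\gamma_2$ with $\gamma_1,\gamma_2\in{\rm SL}_2(\Z)$. Putting $\tau_1=\gamma_2\tau_0$, we get
$$J(q)=j(\tau_1)\qquad\mbox{and}\qquad\overline{J(q)}=j(b^2\tau_1).$$

These two numbers generate a field isomorphic to the function field of $X_0(b^2)$. This curve has at least as many cusps as $b^2$ has divisors, hence at least three, and each cusp is a pole of $j$. By Corollary~\ref{corpoles}, the two numbers cannot both lie in $\EE$. So $J(q)\notin\EE$.

\bigskip

$(iii)$ Let $\Lambda$ be the period lattice. For $u_0\in\Qbar^\times$, Schneider's theorem \cite{schneider} says that $u_0\notin\Lambda$ and that $\wp(u_0)$ is transcendental. Evaluation at $u_0$ thus embeds $\Qbar(\wp)$ in $\C$. This field contains $\wp(az)$ for every $a\neq0$ such that $a\Lambda\subset\Lambda$.

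Let $a$ and $a'$ be two such multipliers with $a/a'$ and $a'/a$ not multipliers. Then $\wp(az)$ has a pole that $\wp(a'z)$ does not have, and conversely. They also have the common pole $0$. This gives three distinct places of the field that they generate. By Corollary~\ref{corpoles},
\begin{equation}\label{eqwp}
\wp(au_0)\ \mbox{ and }\ \wp(a'u_0)\ \mbox{ cannot both lie in }\EE.
\end{equation}
The same conclusion holds if $a=1$ and $a'=n\geq2$ is an integer. Indeed, the field is then $\Qbar(\wp)$, and the poles of $\wp(nz)$ in it are the $n$-torsion points up to sign, of which there are at least four.

Two distinct numbers $ru$ and $r'u$ with $r,r'\in\Q_{>0}$ can be written as $mu_0$ and $nu_0$, where $m$ and $n$ are coprime positive integers. If both are at least $2$, then $m/n$ and $n/m$ are not algebraic integers, so they are not multipliers. The first assertion follows.

If $g_2=4$ and $g_3=0$, the ring of multipliers is $\Z[i]$, and $\overline{\wp(2+i)}=\wp(2-i)$. We conclude by applying \eqref{eqwp} with $a=2+i$, $a'=2-i$ and $u_0=1$.

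\bigskip

$(iv)$ Put $\xi=e^{b\lambda}$. If $\xi\in\EE$ and $|\xi|$ is algebraic, then $1/\xi=\overline\xi/|\xi|^2\in\EE$, so that $\xi$ is a unit. If $e^{b\lambda/n}\in\FF$ for infinitely many $n$, then $\xi$ has an $n$-th root in $\FF$ for infinitely many $n$. In either case, Proposition~\ref{propexp} gives $\xi=\beta e^\alpha$ with $\alpha,\beta\in\Qbar$.

For a suitable logarithm of $\beta$ we then have $\alpha=b\lambda-\log\beta$. By Baker's theorem \cite[Theorem~2.2]{baker}, a linear form in logarithms of algebraic numbers with algebraic coefficients is either zero or transcendental. So $\alpha=0$ and $e^{b\lambda}$ is algebraic. This contradicts the Gelfond--Schneider theorem. \qed

\section{Open questions}\label{secopen}

The exceptions allowed by Theorems~\ref{th1} and~\ref{th2} should not exist when the data are algebraic. For modular forms we expect the following relative version of Nesterenko's theorem.

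\begin{conj}
If $q$ is algebraic and $0<|q|<1$, the values at $q$ of the Eisenstein series $E_2$, $E_4$ and $E_6$ are algebraically independent over $\FF$.
\end{conj}

Our method does not reach this, nor does it decide whether $\sum_{k\geq 1}2^{-k^2}$ belongs to $\EE$. It only detects numbers that generate a curve of a forbidden type, and a single real transcendental number generates an affine line together with its complex conjugate. For the same reason it says nothing about $\pi$ or $\log2$. To exclude these from $\EE$, a new Diophantine argument seems necessary.

\bigskip

Proposition~\ref{propexp} does give information on the ring $\GG$ of values of $G$-functions if one grants Schanuel's conjecture. A proof of that conjecture was announced by OpenAI in December 2026 (see \cite[\S9]{feng} for an account); it is not used in any of the proofs above. The conjecture implies that $\pi$ is not of the form $\beta e^\alpha$ with $\alpha,\beta\in\Qbar$. Now $\pi$ and $1/\pi$ belong to $\GG$ \cite{gvalues}, and if $\pi+i/\pi$ were in $\EE$, then taking real and imaginary parts would make $\pi$ a unit of $\EE$. So Schanuel's conjecture implies
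$$\pi+i/\pi\in\GG\setminus\EE .$$
Can one find an effective period, in the sense of Kontsevich and Zagier, that does not belong to $\EE$?

\bigskip

Finally, Proposition~\ref{propfonda} is not limited to curves: every variety with a Zariski dense point over $\FF$ is unirational. Since Hilbert and Siegel modular varieties of large level are of general type, one may ask for analogues of Theorem~\ref{th2} in several variables. Is the dimension in Theorem~\ref{th2}$(i)$ still bounded independently of the level, at a point that is Zariski dense in such a variety?

\bigskip

\noindent Keywords: $E$-functions, special values, modular forms, differential Galois theory, gonality

\medskip

\noindent MSC 2020: 11J91, 11J89, 11F03, 12H05

\end{document}
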